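# Complete families of embedded CMC surfaces in the three-sphere in every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge2$ we show that the Lawson surface $\xi_{g,1}$ lies in a real-analytic family of embedded constant mean curvature (CMC) surfaces in $S^3$. The family is parametrized by the conformal type and ends in a doubly covered great sphere. This proves a conjecture of Heller, Heller and Traizet, previously known for large $g$. Each member is the unique minimizer of the Willmore energy among surfaces with its symmetries and conformal type. We obtain such families also through the nine Karcher–Pinkall–Sterling surfaces. We further show that all Lawson surfaces $\xi_{m,k}$ of genus at least two are determined by their genus and mirror symmetries, and we prove Kusner's conjecture for surfaces with the mirror symmetries of $\xi_{g,1}$.

## 1. Introduction

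### Previous results

The Willmore energy of a closed surface in $S^3$ is $W=\int(1+H^2)\,dA$.

S. Heller [He] developed a spectral curve theory for genus two CMC surfaces that share the holomorphic, orientation-preserving symmetries of Lawson's minimal surface $\xi_{2,1}$ [La]. It reduces their existence to a unitarity condition which is not known explicitly. Experiments [HS, HHS] indicate that each $\xi_{g,1}$ deforms through CMC surfaces to a doubly covered sphere. Other reflection groups were explored in [BHS].

The best previous theorem is due to Charlton, L. Heller, S. Heller and Traizet [HHT, CHHT]. Using the implicit function theorem at $g=\infty$, they construct this family, with monotone Willmore energy, for **sufficiently large** $g$. The introduction of [HHT] conjectures that the family exists in every genus, and that its members minimize $W$ in their conformal classes.

Kusner [Ku] conjectured that $\xi_{g,1}$ minimizes $W$ in genus $g$. Kusner, Lü and Wang [KLW] proved this in certain symmetry classes. Uniqueness theorems for Lawson surfaces under symmetry assumptions are proved in [KW, KLW, EP]. The groups in these three papers all contain half-turns about great circles lying in the Lawson surface. The groups used below do not.

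### Setting

Let $\Gamma\subset O(4)$ be the finite group generated by the reflections $s_1,\dots,s_4$ in the faces of a Coxeter tetrahedron
$$T=\{y\in S^3:\langle y,\alpha_i\rangle\ge0,\ i=1,\dots,4\}.$$
The $\alpha_i$ are unit vectors with $G_{ij}:=\langle\alpha_i,\alpha_j\rangle=-\cos(\pi/m_{ij})$. Let $\omega_i$ be the vertex opposite the $i$-th face, and put $\Gamma^+=\Gamma\cap SO(4)$.

For $\tau>0$ let $P=[0,\tau]\times[0,1]$, with sides
$$e_1=\{x=0\},\quad e_2=\{x=\tau\},\quad e_3=\{y=0\},\quad e_4=\{y=1\}.$$
Glue $\Gamma\times P$ by $(\gamma s_i,z)\sim(\gamma,z)$ for $z\in e_i$. The result is a closed Riemann surface $M_\tau$ on which $\Gamma$ acts with fundamental domain $P$. The underlying smooth $\Gamma$-surface $M$ does not depend on $\tau$.

We write $\Gamma=[p,q,r]$ if $m_{12}=p$, $m_{23}=q$, $m_{34}=r$ and $m_{13}=m_{14}=m_{24}=2$. For $q\ge3$ the finite cases are, up to reversal:

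* $[2,g+1,2]$ with $g\geq 2$, where $M$ has genus $g$;
* $[3,3,2]$, $[4,3,2]$, $[3,3,3]$, $[3,4,2]$, $[5,3,2]$, $[4,3,3]$, $[3,5,2]$, $[3,4,3]$, $[5,3,3]$, where $M$ has genus $3,5,6,7,11,17,19,73,601$ respectively.

In each case there is an equivariant minimal embedding of $M$ that maps $P$ into $T$. It is $\xi_{g,1}$ in the first case (see [La] and Lemma 8.1), and a Karcher–Pinkall–Sterling surface [KPS] in the others.

### New results

**Theorem A.** Let $\Gamma=[p,q,r]$ with $q\ge3$. For every $\tau\in(0,\infty)$ there is an equivariant conformal CMC embedding $f_\tau:M_\tau\to S^3$, with the following properties.

1. The surfaces depend real-analytically on $\tau$, locally as normal graphs. They form a connected component of the space of equivariant CMC immersions of $M$ modulo equivariant reparametrization.
2. Every $\Gamma^+$-equivariant conformal immersion $f:M_\tau\to S^3$ satisfies $W(f)\ge W(f_\tau)$. If $f$ is $\Gamma$-equivariant, equality holds only if $f$ is congruent to $f_\tau$.
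3. Exactly one member $f_{\tau_0}$ is minimal, namely the Lawson or Karcher–Pinkall–Sterling surface. The derivative $\frac{d}{d\tau}W(f_\tau)$ has the sign of $\tau-\tau_0$.
4. Let $N=|\Gamma\omega_1|$. As $\tau\to\infty$, we have $W(f_\tau)\to4\pi N$. The surfaces converge, as varifolds and in Hausdorff distance, to the $N$ round spheres of radius $\operatorname{dist}(\omega_1,\omega_2)$ centred at the points of $\Gamma\omega_1$. The same holds as $\tau\to0$, with $\omega_4,\omega_3$ in place of $\omega_1,\omega_2$.

Thus the family joins the sphere packing at the vertices of the regular tessellation $\{p,q,r\}$ to that of the dual tessellation.

For $\Gamma=[2,g+1,2]$, the surfaces $M_\tau$ are the curves
$$w^{g+1}=\frac{z^2-e^{2i\varphi}}{z^2-e^{-2i\varphi}},\qquad 0<\varphi<\frac\pi2,$$
of [HHT]. Here $P$ corresponds to the quarter disc with corners $0,1,e^{i\varphi},i$. For $g=2$, the group $\Gamma^+$ is the symmetry group used in [He].

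**Corollary B.** Let $g\ge2$ and $\Gamma=[2,g+1,2]$.

1. Every $M_\tau$ has a conformal CMC embedding $f_\tau$. The surface $f_1$ is $\xi_{g,1}$, and $f_{1/\tau}$ is congruent to $f_\tau$. On $[1,\infty)$ the Willmore energy increases strictly from $\operatorname{Area}(\xi_{g,1})$ to $8\pi$. As $\tau\to\infty$ the surfaces converge to a great sphere with multiplicity two.
2. Every closed connected immersed surface of genus $g$ with $\Gamma$-invariant image has $W\ge\operatorname{Area}(\xi_{g,1})$. Equality holds only for surfaces congruent to $\xi_{g,1}$.

In particular, the values above $8\pi$ reported numerically for $g=2$ in [HHS] do not occur along this family.

**Theorem C.** For any Coxeter tetrahedron in $S^3$ and any labelling of its faces, $M$ has at most one equivariant minimal embedding, up to congruence and reparametrization. In particular, for $mk\ge2$, the surface $\xi_{m,k}$ is the only closed connected embedded minimal surface of genus $mk$ invariant under the reflection group $\mathrm{Dih}_{m+1}\times \mathrm{Dih}_{k+1}\subset O(2)\times O(2)$, up to congruence.

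These results settle the existence conjecture of [HHT]. The minimization conjectures of [HHT] and [Ku] are proved here only within the stated symmetry classes.

### Method

Up to a topological constant, $4W$ is the Dirichlet integral of the Gauss map $\phi=f\wedge\nu:M\to S^5\subset\Lambda^2\mathbb R^4$. We show that $\phi$ is a lowest eigenfunction of the Jacobi operator among equivariant $\Lambda^2\mathbb R^4$-valued maps. A Perron–Frobenius theorem shows that this property persists under deformation. It then yields nondegeneracy, compactness and minimality. It also makes all Plücker coordinates of $\phi$ positive, which yields embeddedness.

The use of lowest eigenfunctions to bound the energy of sphere-valued maps goes back to Li–Yau [LY] and Montiel–Ros [MR]. We also use an argument of Choe and Soret [CS], and the comparison of second variations of Ejiri and Micallef [EM].

## 2. Preliminaries

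In Sections 2 and 3 the Coxeter tetrahedron is arbitrary. The genus of $M$ is at least one, and $\Gamma$ fixes no nonzero vector of $\mathbb R^4$.

Let $f:M\to S^3$ be an equivariant immersion with induced metric $\mathbf g$. Each $s_i$ reverses the orientations of both $M$ and $S^3$, so the unit normal $\nu$ is equivariant. We write
$$d\nu=-df\circ A,\qquad H=\tfrac12\operatorname{tr}A,\qquad L=\Delta+2+|A|^2,\qquad I(v)=-\int vLv .$$
A circle denotes the trace-free part. A variation $X=v\nu+df(Y)$ preserves the conformal structure to first order exactly when
$$(\mathcal L_Y\mathbf g)^\circ=2vA^\circ. \tag{2.1}$$

Let $\mathcal T$ be the space of real parts of holomorphic quadratic differentials. In genus at least two, (2.1) can be solved for $Y$ if and only if $vA^\circ$ is $L^2$-orthogonal to $\mathcal T$. The solution is then unique.

**The modulus.** Uniformizing $P$ and reflecting identifies each invariant conformal structure on $M$ with a unique $M_\tau$. Let $\Theta$ be the invariant tensor equal to $dx^2-dy^2$ on $P$. We claim that
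$$\mathcal T^\Gamma=\mathbb R\,\Theta .$$
Put $\zeta=x+iy$. At a corner whose stabilizer has order $2m$, we have $d\zeta^2=\mathrm{const}\cdot w^{m-2}dw^2$ in a holomorphic coordinate $w$. Every rotation-invariant holomorphic quadratic differential vanishes there to order at least $m-2$. So an invariant element of $\mathcal T$ is $\operatorname{Re}(h\,d\zeta^2)$, with $h$ bounded and holomorphic on $P$ and real on its sides. Such an $h$ is constant, which proves the claim.

In particular, if $H$ is constant then $A^\circ=c\,\Theta$. Here $c\ne0$, since $M$ is not a sphere.

We have
$$\tau^{-1}=\min\Big\{\int_P|dh|^2:\ h|_{e_1}=0,\ h|_{e_2}=1\Big\},$$
with minimizer $x/\tau$. Hence $\tau$ depends analytically on the metric. Under the variation $v\nu$ we get $\dot\tau=-\int_Pv\langle A^\circ,\Theta\rangle$. For a CMC immersion this reads
$$\int_M v\,|A^\circ|^2=-c\,|\Gamma|\,\dot\tau. \tag{2.2}$$

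**The Gauss map.** Put $V=\Lambda^2\mathbb R^4$ and $\phi=f\wedge\nu$. Then $|\phi|=1$ and $|d\phi|^2=2+|A|^2=4(1+H^2)-2K$. Therefore
$$\int|d\phi|^2=4W(f)-4\pi\chi(M). \tag{2.3}$$
From $\Delta f=-2f+2H\nu$ and $\Delta\nu=-|A|^2\nu+2Hf-2\,df(\nabla H)$ we obtain the Ruh–Vilms identity [RV]:
$$L\phi=-2f\wedge df(\nabla H). \tag{2.4}$$

**Normalization.** We call $f$ *normalized* if $f(P)\subset T$. The inward unit conormal along $e_i$ is then $\alpha_i$. An equivariant embedding preserves stabilizers, so it maps the interior of $P$ into a single open chamber. Being normalized is therefore an open condition among equivariant embeddings.

## 3. Uniqueness of the minimal surface

**Lemma 3.1** (cf. [CS]). Let $f$ be an equivariant minimal embedding. If $h\in W^{1,2}(M)$ and $\sum_{\gamma}h\circ\gamma=0$, then $\int|dh|^2\ge2\int h^2$. Equality holds only if $\Delta h=-2h$.

*Proof.* The function $\langle f,\alpha_i\rangle$ is an eigenfunction with eigenvalue $2$. It vanishes exactly on the fixed set of $s_i$. So every component of the complement of that set has first Dirichlet eigenvalue $2$.

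If $u$ is an eigenfunction with eigenvalue less than $2$, it follows that $u-u\circ s_i=0$ for all $i$. Thus $u$ is invariant, and hence orthogonal to $h$. ∎

The lemma applies to the components of any equivariant map $M\to\mathbb R^4$.

*Proof of the first assertion of Theorem C.* Assume that an equivariant minimal embedding exists, and define
$$E(\tau)=\inf\Big\{\tfrac12\int|dF|^2:\ F\in W^{1,2}(M_\tau,S^3)\text{ equivariant}\Big\}.$$
The infimum is attained by a nonconstant map. Averaging test maps over $\Gamma$ shows that a minimizer is weakly harmonic, so it is smooth [Hé]. Stretching $P$ affinely shows that $E$ is continuous.

*Step 1. If $f$ is an equivariant minimal embedding of modulus $\tau$, then $E(\tau)=\operatorname{Area}(f)$, and $E$ has a strict local maximum at $\tau$.*

The equality follows from Lemma 3.1. For small $t\neq0$, the parallel surfaces $f_t$ have smaller area than $f$. By (2.2), their moduli $\tau(t)$ fill a neighbourhood of $\tau$. Finally, $E(\tau(t))\le\operatorname{Area}(f_t)<E(\tau)$.

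*Step 2. $E$ has no local minimum.*

Suppose that $\tau$ is a local minimum, with minimizer $F$. The energy of $F$ is then stationary under affine stretching, so $\int_P(|F_x|^2-|F_y|^2)\,dx\,dy=0$. Since $F$ is harmonic, the trace-free part of its pulled-back metric lies in $\mathcal T^\Gamma=\mathbb R\Theta$. It therefore vanishes, and $F$ is a branched minimal immersion.

A logarithmic cutoff gives an invariant function $\eta$ that vanishes near the branch points and satisfies $\int|d\eta|^2<2\int\eta^2\,dA$. For small $t\ne0$, the map $F_t=\cos(t\eta)F+\sin(t\eta)\nu$ has smaller area than $F$. It is weakly conformal for a smooth invariant conformal structure, whose modulus $\tau(t)$ tends to $\tau$. So $E(\tau(t))<E(\tau)$, a contradiction.

*Step 3.* A continuous function has a local minimum between any two strict local maxima. Hence any two equivariant minimal embeddings $f,f'$ have the same modulus and the same area.

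Regard both as conformal maps of $M_\tau$. The equality case of Lemma 3.1 gives $\Delta f'=-2f'$ in the metric of $f$. Since $|f'|=1$, we get $|df'|^2=2$, so the two metrics agree. Both second fundamental forms are multiples of $\Theta$, and by the Gauss equation they agree up to sign. Thus $f$ and $f'$ are congruent. ∎

## 4. Ground states

In Sections 4–7 we take $\Gamma=[p,q,r]$ with $q\ge3$. The corner $e_2\cap e_3$ is then a zero of $\Theta$. It is therefore an umbilic of every equivariant CMC immersion.

### Blocks

For $\xi\in V$ put $\xi_{ij}=\langle\xi,\alpha_i\wedge\alpha_j\rangle$. The six numbers $\xi_{ij}$ with $i<j$ are coordinates on $V$.

Two pairs $i<j$ and $k<l$ belong to the same *block* if $i,k$ lie in one component of the Coxeter diagram and $j,l$ lie in one component. For a block $B$ let
$$V_B=\{\xi:\xi_{ij}=0\text{ for }ij\notin B\}.$$
Then $V=\bigoplus_BV_B$ is an orthogonal $\Gamma$-invariant decomposition. Since $q\ge3$, the pairs $12,13$ share a block, and so do $24,34$.

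If $\psi:M\to V$ is equivariant, then $\psi_{ij}=0$ on $e_i\cup e_j$. At a corner $e_a\cap e_b$, only the coordinate complementary to $\{a,b\}$ can be nonzero. The four pairs that arise in this way are $13,14,23,24$, and every block contains one of them. So for any equivariant immersion:

$(*)$ *For each block $B$ there is a corner at which $\phi=\phi_B$. Hence the functions $|\phi_B|^2$ are linearly independent.*

### A Perron–Frobenius theorem

**Lemma 4.1.** Fix a smooth invariant metric and a smooth invariant function $U$ on $M$. For each block $B$, the lowest eigenvalue of $-\Delta-U$ on equivariant maps $M\to V_B$ is simple. It has an eigenfunction with $\psi_{ij}>0$ almost everywhere on $P$, for all $ij\in B$.

*Proof.* Let $\pi_l=\frac12(1+s_l)$, acting on $V$. For $i<j$, we have $(\pi_l\xi)_{ij}=0$ if $l\in\{i,j\}$. Otherwise
$$(\pi_l\xi)_{ij}=\xi_{ij}-G_{il}\,\xi_{lj}-G_{jl}\,\xi_{il}. \tag{4.1}$$
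If $G_{il}\ne0$, then $l=i\pm1$, so $l<j$. Likewise $G_{jl}\neq0$ implies $i<l$. Thus the matrix of $\pi_l$ in our coordinates has nonnegative entries.

Any two pairs in a block are connected by moving one index at a time along an edge of the diagram. By (4.1), each matrix entry within a block is therefore positive for some product of the $\pi_l$. For diagonal entries we allow the empty product.

Let $Z_t$, $0\le t\le1$, be Brownian motion on $M$ with generator $\Delta$, started at an interior point $z$ of $P$. Let $\bar Z_t\in P$ be its projection to $M/\Gamma=P$. Almost surely it avoids the corners. List the sides visited by $\bar Z$ in order, deleting consecutive repetitions. This gives an almost surely finite sequence $l_1,\dots,l_n$, whose visits begin at stopping times $t_1<\dots<t_n$.

Between $t_a$ and $t_{a+1}$ (where $t_{n+1}=1$), the path stays in two chambers adjacent along a side of type $l_a$. Recording which of the two it ends in gives
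$$Z_1=\varepsilon_1\cdots\varepsilon_n\bar Z_1,\qquad \varepsilon_a\in\{1,s_{l_a}\}.$$

Reflect the path after time $t_a$ by the reflection fixing $Z_{t_a}$. By the strong Markov property, this preserves the law of $Z$. It leaves $\bar Z$ unchanged, and it changes $\varepsilon_a$ but no other $\varepsilon_b$. Conditionally on $\bar Z$, the $\varepsilon_a$ are therefore independent and uniformly distributed. For equivariant $\psi$, the Feynman–Kac formula becomes
$$(e^{\Delta+U}\psi)(z)=\mathbb E_z\Big[e^{\int_0^1U(\bar Z_t)dt}\ \pi_{l_1}\cdots\pi_{l_n}\,\psi(\bar Z_1)\Big].$$

Every finite sequence without consecutive repetitions occurs with positive probability. This remains true if we require $\bar Z_1$ to lie in a given set of positive measure.

Identify equivariant $L^2$ maps into $V_B$ with $L^2(P\times B)$ by means of the coordinates. We have shown that the compact operator $e^{\Delta+U}$ sends nonzero nonnegative functions to strictly positive ones. By the Jentzsch–Krein–Rutman theorem [Sch, Ch. V], its spectral radius is a simple eigenvalue with a positive eigenfunction. ∎

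**Definition.** An equivariant immersion $f$ is a *ground state* if
$$Q(\psi):=\int|d\psi|^2-(2+|A|^2)|\psi|^2\ \ge0$$
for every equivariant $\psi\in W^{1,2}(M,V)$.

We always have $Q(\phi)=0$. So a ground state satisfies $L\phi=0$, and by (2.4) it has constant mean curvature. By Lemma 4.1 and $(*)$, for a ground state and equivariant $\psi$,
$$Q(\psi)=0\iff\psi=\sum_Bc_B\phi_B\ \text{ with constants }c_B. \tag{4.2}$$

### Consequences

**Lemma 4.2 (total positivity).** Let $f$ be a normalized ground state. For one choice of the sign of $\nu$, and for all $i<j$,
$$\phi_{ij}>0\ \text{ on }P\setminus(e_i\cup e_j),\qquad\phi_{ij}\ge0\ \text{ on }s_lP\ \text{ for }l\ne i,j .$$

*Proof.* In cyclic order, the corners are $(a,b)=(1,3),(3,2),(2,4),(4,1)$. At each of them the conormals $\alpha_a,\alpha_b$ form a basis of the tangent plane, always with the same orientation. Let $i<j$ be complementary to $\{a,b\}$. Up to one global sign, $\phi_{ij}$ at that corner is a positive multiple of $\det(\alpha_a,\alpha_b,\alpha_i,\alpha_j)$.

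The permutations $1324,\ 3214,\ 2413,\ 4123$ are all odd. So we can choose $\nu$ to make all four corner values positive. Each $\phi_B$ is then a positive multiple of the eigenfunction in Lemma 4.1.

Hence $\phi_{ij}\ge0$ on $P$. Since $s_l=2\pi_l-1$, formula (4.1) gives $\phi_{ij}\ge0$ on $s_lP$ for $l\ne i,j$. The strong maximum principle for $L\phi_{ij}=0$ gives strict positivity in the interior of $P$ and on the open sides $e_l$. The corners were treated above. ∎

**Proposition 4.3.** Let $f:M_\tau\to S^3$ be a conformal ground state. Then $f$ has the property stated in Theorem A(2). Moreover, there is at most one normalized conformal ground state embedding of $M_\tau$.

*Proof.* We first show that $Q\ge0$ on $\Gamma^+$-equivariant maps. The involution $\psi\mapsto s_1\psi\circ s_1$ acts on these maps and preserves $Q$. Its $+1$ eigenspace consists of the $\Gamma$-equivariant maps. The Hodge star of $V$ commutes with rotations and anticommutes with reflections. It therefore maps the $-1$ eigenspace to the $+1$ eigenspace, preserving $Q$. This proves the claim.

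Let $f'$ be a $\Gamma^+$-equivariant conformal immersion, with Gauss map $\phi'$. Since $|\phi'|=1$, formula (2.3) gives
$$4\big(W(f')-W(f)\big)=Q(\phi')\ge0 .$$

Suppose that $f'$ is $\Gamma$-equivariant and equality holds. By (4.2) and $(*)$, $\phi'=\sum c_B\phi_B$ with $c_B=\pm1$. Consider the isometries that act by $\pm1$ on each irreducible summand of $\mathbb R^4$. We claim that, up to an overall sign, one of them induces the signs $c_B$.

This is clear if the diagram has at most two components. Otherwise the blocks are $\{23\},\{14\},\{12,13\},\{24,34\}$. The Plücker relation
$$\phi_{12}\phi_{34}-\phi_{13}\phi_{24}+\phi_{14}\phi_{23}=0$$
holds for both $\phi$ and $\phi'$. It gives $c_{14}c_{23}=c_{13}c_{24}$. These are exactly the sign patterns generated by $s_1$, $s_4$ and an overall sign.

So we may assume $\phi'=\pm\phi$. Then $f'=af+b\nu$. Since $df'$ is orthogonal to $f$ and $\nu$, the functions $a,b$ are constant. Hence
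$$df'=df\circ\big((a-bH)-bA^\circ\big).$$
At the umbilic we see that $a-bH\ne0$. Conformality then forces $b=0$, so $f'=\pm f$.

Finally, among the isometries used, only the identity preserves $T$. This gives the last assertion. ∎

## 5. The minimal surface is a ground state

**Lemma 5.1.** $\operatorname{Hom}_\Gamma(\mathbb R^4,V)=0$ and $\operatorname{Hom}_\Gamma(V,\mathcal T)=0$.

*Proof.* A bivector fixed by $s_i$ has $\xi_{ij}=0$ for all $j$. So no nonzero bivector is fixed by three of the $s_i$. An equivariant linear map $\mathbb R^4\to V$ therefore kills every $\omega_i$.

For the second claim, give $M$ its hyperbolic metric, and let $\mathcal K$ be the rank three local system of Killing fields. As $\Gamma$-modules, $\mathcal T\cong H^1(M;\mathcal K)$, since both are the tangent space of Teichmüller space. Also $H^0(M;\mathcal K)=H^2(M;\mathcal K)=0$.

Use invariant cellular cochains for the tiling of $M$ by copies of $P$. Their Euler characteristic gives
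$$-\dim(\mathcal T\otimes V)^\Gamma=\sum_{\sigma\text{ a cell of }P}(-1)^{\dim\sigma}\dim(\mathcal K_\sigma\otimes V)^{\Gamma_\sigma}.$$

The face contributes $18$. A reflection has trace zero on $V$, so each side contributes $-9$. At a corner with tangent representation $R$, we have
$$\mathcal K_\sigma\cong R\oplus\Lambda^2R,\qquad V\cong\mathbb R\oplus2R\oplus\Lambda^2R.$$
The corner therefore contributes $2\dim\operatorname{End}_{\Gamma_\sigma}(R)+1$. This is $5$ at each of the three corners with $m_{ij}=2$, and $3$ at $e_2\cap e_3$. The total is $18-36+15+3=0$. ∎

**Proposition 5.2.** An equivariant minimal embedding $f$ is a ground state. Moreover,
$$I(u)\ge0\quad\text{for every smooth invariant }u\text{ with }\int u|A|^2=0. \tag{5.1}$$

*Proof.* Suppose that $X=v\nu+df(Y)$ satisfies (2.1). Along $(f+tX)/|f+tX|$, the difference between the energy $\frac12\int|d\,\cdot\,|^2$ and the area is $O(t^4)$. The two second variations therefore agree, as in [EM]:
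$$I(v)=\int|dX|^2-2|X|^2. \tag{5.2}$$

Let $\psi:M\to V$ be smooth and equivariant, and put $v_\xi=\langle\psi,\xi\rangle$ for $\xi\in V$. The orthogonal projection of $v_\xi A$ to $\mathcal T$ depends linearly and equivariantly on $\xi$. By Lemma 5.1 it is zero.

So (2.1) has a unique solution $Y_\xi$. The field $X_\xi=v_\xi\nu+df(Y_\xi)$ satisfies $X_{\gamma\xi}(\gamma z)=\gamma X_\xi(z)$. For fixed $z$, the expression $\sum_\gamma\langle X_\xi(\gamma z),a\rangle$ is then an invariant bilinear form in $(\xi,a)\in V\times\mathbb R^4$. By Lemma 5.1 it vanishes.

Lemma 3.1 thus applies to the components of $X_\xi$, and (5.2) gives $I(v_\xi)\ge0$. Summing over an orthonormal basis of $V$ gives $Q(\psi)\ge0$.

For (5.1), the invariant tensor $uA$ is orthogonal to $\Theta$, hence to all of $\mathcal T$. The corresponding $X$ is equivariant, so (5.2) and Lemma 3.1 apply again. ∎

## 6. Continuation in the modulus

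Let $\mathcal S$ be the set of $\tau$ for which $M_\tau$ has a normalized conformal ground state embedding. By Proposition 5.2, $\mathcal S$ is nonempty. We show that it is open and closed in $(0,\infty)$.

### Openness

**Proposition 6.1.** Let $f$ be a ground state. The equivariant CMC normal graphs near $f$ form a real-analytic arc with coordinate $\tau$. All of them are ground states.

*Proof.* Let $f^v$ be the normal graph of an invariant function $v$. The map
$$C^{2,\alpha}(M)^\Gamma\times\mathbb R\to C^{0,\alpha}(M)^\Gamma\times\mathbb R,\qquad(v,h)\mapsto\big(H(f^v)-h,\ \tau(f^v)\big)$$
is analytic near $(0,H)$. Its derivative there is Fredholm of index zero. We show that it is injective.

A kernel element is given by a smooth invariant $v$ with $Lv$ constant and $\dot\tau=0$. By (2.2), $vA^\circ\perp\mathcal T$. So (2.1) has an invariant solution $Y$. Vary $f$ in the direction $v\nu+df(Y)$. To first order the conformal structure is fixed, and $\dot H=\frac12Lv$ is constant.

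Multiply (2.4) by $dA$ and differentiate. The operator $\Delta(\cdot)\,dA$ depends only on the conformal structure, and the right side has derivative zero. We obtain $L\dot\phi=\mu\phi$ for some function $\mu$.

Since $\langle\dot\phi,\phi\rangle=0$, it follows that $Q(\dot\phi)=0$. By (4.2), $\dot\phi=\sum c_B\phi_B$. Then $\sum c_B|\phi_B|^2=\langle\dot\phi,\phi\rangle=0$, and $(*)$ gives $\dot\phi=0$. On the other hand,
$$\dot\phi=df(Y)\wedge\nu-f\wedge df(\nabla v+AY).$$
Hence $Y=0$. By (2.1), $vA^\circ=0$, so $v=0$.

The inverse function theorem now gives the arc. At $f$, the second eigenvalue of $-L$ on each block is positive, by Lemma 4.1. It stays positive nearby. At a nearby CMC surface, $\phi_B$ is a nonzero solution of $L\phi_B=0$. So $0$ is the lowest eigenvalue on each block. ∎

### Compactness

Fix $\delta>0$. For $\tau\ge\delta$, give $M_\tau$ the invariant conformal metric $\mathbf g_0$ obtained from $dx^2+dy^2$ by smoothing the cone points in a way independent of $\tau$.

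**Lemma 6.2.** There is a constant $C=C(\Gamma,\delta)$ such that every conformal ground state on $M_\tau$, $\tau\ge\delta$, satisfies $|df|_{\mathbf g_0}\le|d\phi|_{\mathbf g_0}\le C$.

*Proof.* The first inequality follows from $|d\phi|^2=2+|A|^2$.

Let $D$ be a $\Gamma_z$-invariant disc about $z\in M$, disjoint from its other translates. Let $\eta\in C_c^\infty(D)$ be $\Gamma_z$-invariant. The vector $\phi(z)$ is fixed by $\Gamma_z$, so $\eta\,\phi(z)$ extends to an equivariant map. Therefore $Q\ge0$ gives
$$\int\eta^2|d\phi|^2\le\int|d\eta|^2 .$$
A logarithmic cutoff makes the energy of the harmonic map $\phi$ as small as we wish on a smaller concentric disc.

Choose such discs first at the corners, then along the sides, and then in the interior. Their radii can be bounded below independently of $\tau\ge\delta$. The $\varepsilon$-regularity theorem [SU] gives the bound. ∎

Suppose that $\tau_n\in\mathcal S$ and $\tau_n\to\tau\in(0,\infty)$. Let $f_n$ be the corresponding embeddings. Identify the domains equivariantly so that the metrics $\mathbf g_0$ converge smoothly. Write the induced metrics as $e^{2u_n}\mathbf g_0$.

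By Lemma 6.2, $(2+|A_n|^2)e^{2u_n}$ is bounded. By the Gauss equation, $\Delta_0u_n$ is bounded, so $u_n$ has bounded oscillation. The image of $f_n$ has diameter at least one, because every $\Gamma$-orbit has barycentre $0$. Thus $u_n$ is bounded, and hence so is $H_n$.

Apply elliptic regularity to $\Delta_0f_n=e^{2u_n}(2H_n\nu_n-2f_n)$. A subsequence converges smoothly to a conformal immersion $f$ of $M_\tau$, which is a normalized ground state.

### Embeddedness

**Lemma 6.3.** The limit $f$ is an embedding.

*Proof.* Choose $\nu$ as in Lemma 4.2. In this proof write $F_j=\langle f,\alpha_j\rangle$ and $N_j=\langle\nu,\alpha_j\rangle$, so that
$$\phi_{jl}=F_jN_l-F_lN_j.$$

Suppose that $y\in T$ has several preimages. Let $J=\{j:\langle y,\alpha_j\rangle=0\}$. Then $|J|\le3$ and $\Gamma_y=\langle s_j:j\in J\rangle$. Since $f(P)\subset T$, every preimage of $y$ is a $\Gamma_y$-translate of a preimage in $P$.

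The sheets through $y$ have a common normal line $\ell$, because the $f_n$ are embedded. Near $y$, the surface $f_n(M)$ consists of disjoint graphs. Adjacent graphs have opposite normals, since $f_n(M)$ bounds a domain. So two preimages of $y$ have opposite normals.

The group $\Gamma_y$ preserves $\ell$. If it acted trivially on $\ell$, two points of $P$ would have opposite values of $\phi$. This contradicts Lemma 4.2. Hence $\ell=\mathbb R\alpha_i$ for some $i\in J$. Since each $s_j$ with $j\in J$ preserves $\ell$, we have $G_{ij}=0$ for all $j\in J\setminus\{i\}$.

Take a preimage $z\in P$. Reversing the labels and replacing $\nu$ by $-\nu$ preserves the conclusion of Lemma 4.2. So we may assume $\nu(z)=\alpha_i$.

For $j>i$ we have $0\le\phi_{ij}(z)=-F_j(z)$. Thus $j\in J$ and $G_{ij}=0$. This excludes $i=1$, since $|J|\le3$. It also excludes $i=2$, since $G_{23}\ne0$.

*Case $i=3$.* At $z$ we have $F_3=F_4=N_4=0$. Hence $\phi_{14}(z)=\phi_{24}(z)=0$, and Lemma 4.2 gives $z\in e_4$. At $z$ we also have $\phi_{34}=0$ and $d\phi_{34}=-dF_4$. So $\phi_{34}$ is negative at nearby interior points of $P$, a contradiction.

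*Case $i=4$.* At $z$ we have $N_1=N_2=0$ and $N_3\le0$. So $\phi_{12},\phi_{13},\phi_{23}$ are nonpositive at $z$, and therefore zero. By Lemma 4.2, $z=e_a\cap e_3$, where $\{a,b\}=\{1,2\}$. It follows that $J=\{a,3,4\}$, $F_b(z)>0$ and $N_3(z)=0$.

The stabilizer of $z$ fixes $\alpha_4$. So $F_4\ge0$ in a full neighbourhood of $z$, with $F_4(z)=0$. At $z$ we obtain
$$A=\operatorname{Hess}F_4\ge0,\qquad d\phi_{b3}=-F_b\,A(\alpha_3,\cdot).$$

If $a=1$, then near $z$ the set $P\cup s_1P$ is a half-disc bounded by the fixed curve of $s_3$. The function $\phi_{23}$ is positive inside it and zero on that curve. Hopf's boundary lemma gives $d\phi_{23}(\alpha_3)>0$. This contradicts $A\ge0$.

If $a=2$, then $z$ is an umbilic, and $d\phi_{13}=-F_1H\,dF_3$ at $z$. Since $\phi_{13}\ge0$ on $P$, we get $H\le0$. Together with $A\geq0$ this gives $H=0$. Then $\Delta F_4=-2F_4$, and the strong maximum principle gives $F_4\equiv0$ near $z$. Hence $\nu\equiv\alpha_4$ and $\phi_{12}\equiv0$ near $z$, contradicting Lemma 4.2. ∎

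*Proof of Theorem A(1) and (2).* We have shown that $\mathcal S=(0,\infty)$. Let $f_\tau$ be the normalized conformal ground state embedding of $M_\tau$. By Proposition 4.3 it is unique and satisfies (2).

By uniqueness and Proposition 6.1, the family is analytic, and it is open in the space of equivariant CMC immersions. It is closed there because the modulus is continuous. ∎

## 7. The energy and the ends of the family

*Proof of Theorem A(3).* By Section 3, exactly one $f_\tau$ is minimal. Call its parameter $\tau_0$.

Let $v$ be the normal velocity of the family, and put $m=\int v|A^\circ|^2$. By (2.2), $m\ne0$ for every $\tau$. The first variation of $W$ gives
$$W'=\int v\,(\Delta H+|A^\circ|^2H)=mH .$$
So $\tau_0$ is the only critical point. It suffices to show that $W''(\tau_0)=mH'>0$.

At $\tau_0$, let $a$ be the area and $b=\int|A|^2$. Put $u=v-m/b$ and $\theta=2H'-2m/b$. Then $\int u|A|^2=0$. Since $Lv=2H'$,
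$$Lu=\theta-\frac mb|A|^2 .$$
Integrating gives $2\int u=a\theta-m$. By (5.1),
$$0\le 2I(u)=-2\theta\int u=m\theta-a\theta^2 .$$
Hence $m\theta\ge0$, which means $mH'\ge m^2/b>0$. ∎

*Proof of Theorem A(4).* Reversing the labels replaces $\tau$ by $1/\tau$. So we only treat $\tau\to\infty$.

Put $N'=|\Gamma\omega_2|$. We have $|\Gamma_{\omega_2}|=4r$ and $|\Gamma_{\omega_1}|\ge2qr$, so $N'>N$. For $0<R<\tau$, the part of $M_\tau$ over $\{x\le\tau-R\}$ consists of $N'$ flat cylinders. The rest consists of $N$ spheres with holes. Therefore $\chi(M)=2N-2N'$.

*Step 1: an upper bound.* For $i=1,2$ consider the spherical triangles
$$T_i=\{n\in S^3\cap\omega_i^\perp:\langle n,\alpha_j\rangle\ge0\text{ for }j\ne i\}.$$
Their areas are $4\pi N/|\Gamma|$ and $4\pi N'/|\Gamma|$. Let $n_i$ be the vertex of $T_i$ orthogonal to $\alpha_3$ and $\alpha_4$. Then
$$\omega_1\wedge n_1=n_2\wedge\omega_2=:\xi .$$

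Map the infinite half-strip with sides $e_2,e_3,e_4$ conformally or anticonformally onto $\omega_1\wedge T_1$, matching sides with the same label. Likewise map the half-strip with sides $e_1,e_3,e_4$ onto $T_2\wedge\omega_2$. Both maps converge exponentially to $\xi$ at infinity.

Interpolate linearly between them near $x=\tau/2$, and normalize to unit length. The resulting map sends each $e_j$ into the fixed space of $s_j$. It therefore extends to an equivariant map $\psi$ with $|\psi|=1$ and
$$\int|d\psi|^2=8\pi(N+N')+o(1).$$
Now $Q(\psi)\ge0$ and (2.3) give
$$W(f_\tau)\le4\pi N+o(1). \tag{7.1}$$

*Step 2: limits.* Simon's inequality $\operatorname{diam}^2\le C\cdot\operatorname{Area}\cdot W$ [Si, Lemma 1.1] bounds the area from below. By (7.1), $H$ is then bounded. Pass to a sequence $\tau\to\infty$ along which $H$ converges.

By Lemma 6.2, about any sequence of base points a subsequence converges smoothly on compact sets. The limit is a weakly conformal finite-energy solution of the CMC equation on a punctured sphere. It extends across the punctures as a weak solution, and hence smoothly [Ri]. By Hopf's theorem it is constant or a branched cover of a round sphere. In the second case it contributes $4\pi$ times its degree to $W$.

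A nonconstant limit whose base points move infinitely far from $e_2$ would occur in each of the $N'$ cylinders. This contradicts (7.1). So, given $\varepsilon>0$, there is $R$ such that $|df_\tau|_{\mathbf g_0}\le\varepsilon$ over $\{x\le\tau-R\}$ for all large $\tau$ in the sequence.

Let $a(t)$ be the area of one cylinder over $\{x\le t\}$, for $t\le\tau-R$. The Michael–Simon inequality [MS] gives $a(t)^{1/2}\le C(\varepsilon+a(t))$. Since $a$ is continuous and $a(0)=0$, it follows that $a(t)\le C'\varepsilon^2$ when $\varepsilon$ is small. Thus the cylinders carry no area in the limit.

The limit $F$ based at $e_2$ is therefore nonconstant. By (7.1) it has degree one. It is a $\Gamma_{\omega_1}$-equivariant conformal diffeomorphism onto a round sphere. Its normal is equivariant too, so the centre of this sphere is $\pm\omega_1$. The surfaces converge as varifolds to the $N$ translates of this sphere, and $W\to4\pi N$. Since $H$ is bounded, the monotonicity formula gives Hausdorff convergence.

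*Step 3: the radius.* The closure of the image of the half-strip under $F$ is
$$D=\{\cos\rho\ \omega_1+\sin\rho\ n:n\in T_1\}\subset T$$
for some $\rho\in(0,\pi)$. The Hausdorff limit $\Gamma D$ is connected. So $D$ meets the face $\alpha_1^\perp$; otherwise $\Gamma D$ would be separated by the disjoint open stars of the points of $\Gamma\omega_1$.

Since $\alpha_1\perp\alpha_3,\alpha_4$, we have $\alpha_1=\lambda\omega_1-\mu n_1$. Here $\lambda>0$, and $\mu\ge0$ because $\langle\alpha_1,\omega_2\rangle=0$ and $\operatorname{dist}(\omega_1,\omega_2)\le\pi/2$. Hence the minimum of $\langle\cdot,\alpha_1\rangle$ on $D$, which is zero, is attained at $n=n_1$. That point lies on the faces $1,3,4$ of $T$, so it is $\omega_2$.

Thus $\rho=\operatorname{dist}(\omega_1,\omega_2)$. The limit does not depend on the sequence, and (4) follows. ∎

## 8. The Lawson surfaces

**Lemma 8.1.** Let $mk\ge2$, $a=m+1$, $b=k+1$ and $\Gamma=\mathrm{Dih}_a\times \mathrm{Dih}_b$. Label the faces so that $m_{23}=a$ and $m_{14}=b$. Let $\Sigma$ be a closed connected embedded $\Gamma$-invariant surface of genus $mk$. After applying a symmetry of $T$, the surface $\Sigma$ is the image of a normalized equivariant embedding of $M$.

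*Proof.* The surface $\Sigma$ meets every mirror orthogonally. Otherwise a reflection would fix a point of $\Sigma$ and act trivially on its tangent plane. It would then fix all of $\Sigma$, which is impossible.

Thus $P'=\Sigma\cap T\cong\Sigma/\Gamma$ is a connected surface with corners, and it avoids the vertices of $T$. It meets all four faces, since $\Sigma$ is connected. If its corner angles are $\pi/m_c$, then
$$\chi(P')-\sum_c\Big(\frac12-\frac1{2m_c}\Big)=\frac{\chi(\Sigma)}{|\Gamma|}=-\frac12+\frac1{2a}+\frac1{2b}\in\Big(-\frac12,0\Big).$$
Each term of the sum is at least $\frac14$.

If $\chi(P')\le0$, there must be exactly one corner. This is impossible, because the two sides at a corner lie in different faces. So $P'$ is a disc with four or five corners.

Call a corner *mixed* if it joins a face in $\{2,3\}$ to a face in $\{1,4\}$. The number of mixed corners is even. With five corners, at least one is unmixed. The left side is then at most $-\frac12+\frac1{2a}$ or $-\frac12+\frac1{2b}$, which is too small. With four mixed corners, the left side is zero.

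So $P'$ is a quadrilateral in which sides $2,3$ are adjacent and sides $1,4$ are adjacent. The two possible cyclic arrangements are exchanged by the symmetry of $T$ that swaps faces $1$ and $4$. ∎

The lemma applies to $\xi_{m,k}$ itself. Together with Section 3, it completes the proof of Theorem C.

*Proof of Corollary B.* For $\Gamma=[2,g+1,2]$, the relabelling $\alpha_i\mapsto\alpha_{5-i}$ is an isometry. By uniqueness it carries the surface $f_\tau$ to $f_{1/\tau}$. Hence $\tau_0=1$. Also $\Gamma\omega_1=\{\pm\alpha_1\}$ and $\operatorname{dist}(\omega_1,\omega_2)=\pi/2$. Part (1) now follows from Theorem A.

For part (2), a surface that is not embedded has $W\ge8\pi>\operatorname{Area}(\xi_{g,1})$ by [LY]. By Lemma 8.1, an embedded one is congruent to the image of an equivariant conformal embedding $f$ of some $M_\tau$. Theorem A(2) and (3) give
$$W(f)\ge W(f_\tau)\ge W(f_1)=\operatorname{Area}(\xi_{g,1}).$$
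Equality throughout holds only if $\tau=1$ and $f$ is congruent to $f_1$. ∎
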